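\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\title{Spreading Speed and Convergence to Traveling Waves in Thermo-Diffusive
Systems with Lewis Number Close to One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the thermo-diffusive system of combustion theory, which also describes
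higher order autocatalysis. For a Lewis number different from one, the system has
no comparison principle, and whether a localized ignition spreads at the speed of
the planar flame is a long-standing question. We answer it affirmatively for Lewis
numbers in an interval around one, in every dimension and without symmetry. In
dimension one, we prove uniform convergence to a pair of minimal traveling waves.
The main tool is a quotient of two weighted integrals which eventually decreases
in time.
\end{abstract}

\tableofcontents

\section{Introduction}

How fast a flame spreads from a spark is one of the oldest questions in the theory
of reaction-diffusion equations. The standard constant density model (see
\cite{MS}) is the thermo-diffusive system
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&u_t=\Delta u+vf(u), && t>0,\ x\in\R^N,\\
&v_t=d\Delta v-vf(u), && t>0,\ x\in\R^N.
\end{aligned}
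\right.
\end{equation}
Here $u$ is the temperature, $v$ is the concentration of fuel, and $1/d$ is the
Lewis number. Typical reaction rates are those with an ignition temperature and
the Arrhenius law $f(u)=e^{-E/u}$. The choice $f(u)=u^2$ gives the cubic
autocatalysis $A+2B\to3B$. In all these examples $f'(0)=0$, so that the speed
cannot be found by linearizing at the fresh state $(u,v)=(0,1)$.

If $d=1$ and $u+v=1$ initially, then \eqref{sys} reduces to the scalar equation
\begin{equation}\label{scalar}
w_t=\Delta w+g_*(w),\qquad g_*(w):=(1-w)f(w).
\end{equation}
Let $c_*$ be its minimal wave speed. For a solution which has compactly supported
initial datum and tends to $1$ locally uniformly, two classical facts hold:
\begin{itemize}
\item[(1)] it spreads at the speed $c_*$ in every direction (Aronson and
Weinberger \cite{AW});
\item[(2)] if $N=1$, it converges to a pair of traveling waves (see Kanel'
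\cite{Kanel}, Rothe \cite{Rothe} and Roquejoffre \cite{Roq}).
\end{itemize}
The purpose of this paper is to extend both facts to \eqref{sys} for all $d$ in a
neighborhood of $1$.

\subsection{Traveling waves and spreading for unequal diffusivities}

A planar traveling wave of \eqref{sys} is a solution of
\begin{equation}\label{tw}
\left\{
\begin{aligned}
&U''+cU'+Vf(U)=0,\qquad dV''+cV'-Vf(U)=0,\qquad U,V>0,\\
&(U,V)(-\infty)=(1,0),\qquad (U,V)(+\infty)=(0,1).
\end{aligned}
\right.
\end{equation}
Such waves were constructed by Berestycki, Nicolaenko and Scheurer \cite{BNS} for
ignition rates and by Marion \cite{Marion} for positive rates. For autocatalysis we
refer to Billingham and Needham \cite{BN1} and to Chen and Qi \cite{CQ07}. Formal
asymptotics and computations in \cite{BN2} indicate that a localized input of
autocatalyst develops into the wave of minimal speed.

The rigorous results on the Cauchy problem are of three kinds. Firstly, there are
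bounds on the temperature. They are due to Martin and Pierre \cite{MP} for
$d\ge1$. For $d<1$, see Collet and Xin \cite{CX}, Herrero, Lacey and Vel\'azquez
\cite{HLV}, La, Roquejoffre and Ryzhik \cite{LRR}, and Wang \cite{Wang}. Secondly,
for the KPP rate $f(u)=u$, Chen and Qi \cite{CQ08} located the front on the line.
In that case the speed is given by the linearization and does not depend on $d$.
Thirdly, there are stability theorems for small perturbations of a wave. Focant and
Gallay \cite{FG} and Li and Wu \cite{LW} treated autocatalytic fronts with $d$
close to $1$, and Ghazaryan, Latushkin and Schecter \cite{GLS} derived nonlinear
stability from spectral assumptions. The recent results \cite{ACR,RW} for other
systems without comparison principle also concern data close to a front.

Global convergence without the maximum principle is known for gradient systems;
see Gallay and Risler \cite{GR} and Oliver-Bonafoux and Risler \cite{OR}. No
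gradient structure is known for \eqref{sys}. To the best of our knowledge, when
$f'(0)=0$, neither (1) nor (2) has been established for any positive $d\ne1$.

Some restriction on $d$ is to be expected. Asymptotic and numerical studies show
that planar waves lose their stability to cellular or pulsating fronts when $d$ is
far enough from $1$; see \cite{BCM,HPSS,Siv}.

\subsection{Intuitive explanation of the proof}

Put $\eps=d-1$. The enthalpy $h=u+v-1$ satisfies
\begin{equation}\label{heq}
u_t=\Delta u+g_*(u)+hf(u),\qquad h_t=\Delta h+\eps\Delta v=d\Delta h-\eps\Delta u.
\end{equation}
The first difficulty is that \eqref{heq} only gives $h=O(\eps\log t)$. We obtain
$h=O(\eps)$ by sliding cones of slope slightly less than $c_*$ until they touch the
hot region. At a contact point the recent past is cold, so $h$ is small there. A
super-solution then shows that a fully developed flame must be close by.

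The second difficulty is more serious. Even when $h=O(\eps)$, comparison with
scalar equations leaves an error $O(\eps t)$ in the position of the front. To remove
it, we write the minimal wave as $U'=-\eta(U)$, fix a direction $e$, and consider
\[
E=\frac12\int e^{c(x\cdot e-ct)}|\nabla u+\eta(u)e|^2dx,\qquad
I=\int e^{c(x\cdot e-ct)}\int_0^u\eta(s)\,ds\,dx .
\]
If $u\approx U(x\cdot e-ct-a(y,t))$, where $y$ is the transversal variable, then
$\omega=e^{ca/2}$ nearly solves the heat equation, and $E/I$ is a multiple of its
Rayleigh quotient. A nonnegative function on $\R^{N-1}$ is never close to an
eigenfunction of $-\Delta$ with positive eigenvalue. The quotient therefore
decreases at a definite rate, and this leaves room to absorb the coupling with $h$.
After a correction of $E$, the quotient $\lambda$ satisfies
$\lambda'\le-\gamma\lambda^2$. This gives $|\log I|=O(\log t)$ and locates the front.

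Several ingredients come from earlier work. The shape defect $\nabla u+\eta(u)e$
and the energy $E$ are due to An, Henderson and Ryzhik \cite{AHR} for scalar
equations. Exponentially weighted energies and the translation identity in
\eqref{ident} are standard in the variational theory of fronts
\cite{FM,GR,Muratov}. The super-solution in \S\ref{sec:super} replaces the tail of
a wave by an exponential whose rate lies between the two linearized roots; this is
the slicing device of Wu, Xiao and Zhou \cite{WXZ}. The estimates of $h$ use the
singular integral of \cite{HLV,LRR}, together with the observation in \cite{LRR}
that only the times of active burning contribute to it. Lemma~\ref{lem:slide} is a
sliding argument in the manner of \cite{BH}, and Lemma~\ref{lem:pos} uses an
inequality of Lions and Villani \cite{LV}.

\subsection{Outline of the paper}

Section 2 states the results. Section 3 constructs the minimal wave and bounds the
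temperature. Section 4 shows that the flame has bounded width and that $h$ is small.
In Section 5 we prove a coercivity inequality at a fixed time. Section 6 derives the
monotonicity of the quotient and completes the proofs of the theorems.

\section{Main results}

We make the following assumptions on the reaction rate and the initial datum.
\begin{itemize}
\item[(A1)] $f\in C^2([0,\infty))$, $f'(0)=0$, and there is $\theta\in[0,1)$ such
that $f=0$ on $[0,\theta]$ and $f>0$ on $(\theta,\infty)$.
\item[(A2)] $u_0,v_0$ are measurable, $0\le u_0\le M$, $0\le v_0\le1$,
$u_0+v_0\ge1$, and $(u_0,v_0)=(0,1)$ outside a nonempty compact convex set $K$.
\end{itemize}
Thus both $v_0\equiv1$ and $v_0=1-u_0$ are allowed. Since small sparks may die out,
we also need an ignition condition. For a compactly supported $\psi$ with
$0\le\psi\le1$, let $w_\psi$ be the solution of \eqref{scalar} with initial datum
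$\psi$. We call $\psi$ \emph{igniting} if $w_\psi\to1$ locally uniformly as
$t\to\infty$. Fix one igniting function $\psi$.
\begin{itemize}
\item[(A3)] There are $t_0\ge0$ and $D\ge0$ such that every $p\in\partial K$ lies
within distance $D$ of a point $x_p$ with $u(\cdot,t_0)\ge\psi(\cdot-x_p)$.
\end{itemize}
For example, (A3) holds with $t_0=0$ and $D=\max_{p\in K}|p|$ as soon as
$u_0\ge\psi$.

We show in Section 3 that, for $d$ close to $1$, the solution is global and
\eqref{tw} has a minimal speed $c_d$. We denote the corresponding wave by $(U,V)$.

\subsection{The spreading speed}

\begin{theorem}\label{th1}
Let $N\ge1$ and $M>0$, let $f$ satisfy {\rm(A1)}, and let $\psi$ be igniting. There
exist $\eps_0>0$ and $C>0$ with the following property. Assume that {\rm(A2)} and
{\rm(A3)} hold and that
\begin{equation}\label{small}
|d-1|\le\eps_0,\qquad (d-1)\log(2+D+t_0)\le\eps_0 .
\end{equation}
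Then the solution of \eqref{sys} satisfies
\begin{equation}\label{spread}
\left\{
\begin{aligned}
&\lim_{t\to\infty}\ \sup_{|x|\ge c_dt+C\log t}\big(u+|1-v|\big)=0,\\
&\lim_{t\to\infty}\ \sup_{|x|\le c_dt-C\sqrt{t\log t}}\big(|u-1|+v\big)=0.
\end{aligned}
\right.
\end{equation}
Moreover, for all large $t$ and all unit vectors $e$,
\begin{equation}\label{support}
\Big|\max\big\{x\cdot e:\ u(x,t)\ge\tfrac12\big\}-c_dt\Big|\le C\log t .
\end{equation}
\end{theorem}

\subsection{Convergence to the minimal wave}

\begin{theorem}\label{th2}
Let $N=1$. Under the assumptions of Theorem~\ref{th1}, there exist $x_+,x_-\in\R$
such that, as $t\to\infty$,
\[
\sup_{\pm x\ge0}\big|(u,v)(x,t)-(U,V)(\pm x-c_dt-x_\pm)\big|=O(t^{-1/2}).
\]
\end{theorem}

The second condition in \eqref{small} is void when $d\le1$. This gives the first
two statements below.

\begin{corollary}\label{cor}
Assume {\rm(A1)} and {\rm(A2)}, and let $\theta'\in(\theta,1)$. There exist
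$\eps_1>0$ and $R_1>0$, depending only on $N,f,M,\theta'$, such that the conclusions
of Theorems~\ref{th1} and~\ref{th2} hold in each of the following cases:
\begin{itemize}
\item[(1)] $1-\eps_1\le d\le1$ and $u\to1$ locally uniformly;
\item[(2)] $1-\eps_1\le d\le1$, $f(u)=u^2$, $N\le2$, and $u_0$ is not zero almost
everywhere;
\item[(3)] $|d-1|\le\eps_1$, $K$ is a ball of any radius larger than $R_1$, and
$u_0\ge\theta'$ on $K$.
\end{itemize}
\end{corollary}

\begin{remark}
The data need not be symmetric or close to a wave, and no spectral or growth
assumption is made. On the other hand, the results have three limitations. The
number $\eps_0$ comes partly from compactness and is not explicit. For $d>1$, the
flame has to start within a distance and a time of order $e^{\eps_0/(d-1)}$ from
$\partial K\times\{0\}$. Finally, we expect that $\sqrt{t\log t}$ in \eqref{spread}
can be replaced by $\log t$, but we do not prove this for $N\ge2$.
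\end{remark}

\section{Preliminary}

From now on $\eps=d-1$ and $|\eps|\le\eps_0$, where $\eps_0$ will be decreased
finitely many times. The letters $C$ and $\gamma$ denote positive constants which
depend only on $N,f,M,\psi$. The letter $C'$ denotes a constant which may also
depend on the solution. So may the meaning of ``large $t$''.

\subsection{The scalar equation}

We use the following results of \cite{AW}.
\begin{itemize}
\item[(S1)] Equation \eqref{scalar} has a decreasing wave $U_*$ from $1$ to $0$ with
speed $c_*>0$ and $U_*'/U_*\to-c_*$ at $+\infty$. If we write $U_*'=-\eta_*(U_*)$,
then $\eta_*\in C^1([0,1])$, $\eta_*(c_*-\eta_*')=g_*$ and $\eta_*'(0)=c_*$.
\item[(S2)] If $\theta'\in(\theta,1)$ and $R$ is large, then $\theta'\one_{B_R}$ is
igniting. If $\varphi$ is igniting and $\sigma<c_*$, then $w_\varphi\to1$ uniformly
in $|x|\le\sigma t$.
\end{itemize}
Set
\[
\nu=\frac{c_*^2}{100},\qquad k=\frac{2c_*}{3}.
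\]
We fix $\theta_0\in(\theta,1)$ such that $|f'|\le\nu$ on $[0,\theta_0]$, and $R$
such that $\theta_0\one_{B_R}$ is igniting. We also put
$\theta_1=(\theta+\theta_0)/2$.

\subsection{The minimal traveling wave}

We need estimates on the wave that are uniform in $d$, so we include its
construction.

\begin{proposition}\label{prop:wave}
For small $\eps_0$, problem \eqref{tw} has a minimal speed $c=c_d$, and $c_d\to c_*$
as $d\to1$. There are $r>0$, independent of $d$, and functions
$\eta,H\in C^2((0,1+r])$ such that the minimal wave satisfies $U'=-\eta(U)$ and
$U+V-1=H(U)$. On $(0,1+r]$ we have
\begin{equation}\label{etaH}
\eta(c-\eta')=g:=(1-u+H)f,\qquad cH=(dH'-\eps)\eta,
\end{equation}
\begin{equation}\label{etabd}
|H|\le C|\eps||1-u|,\qquad |\eta|\ge\gamma u|1-u|,\qquad |\eta'|+|\eta''|\le C.
\end{equation}
Moreover, $\eta$ has the sign of $1-u$, $\eta(0^+)=0$,
\begin{equation}\label{etasign}
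\eta'\ge\tfrac34c\ \text{ on }(0,\theta_0],\qquad \eta'\le0\ \text{ on }[1-r,1+r],
\end{equation}
and $\eta\to\eta_*$ uniformly on $(0,1]$ as $d\to1$.
\end{proposition}

\begin{proof}
\step{1} Let $\mathsf H=U+V-1$. Adding the equations in \eqref{tw} and integrating,
we obtain
\[
U''+cU'+(1-U+\mathsf H)f(U)=0,\qquad d\mathsf H'+c\mathsf H=\eps U'.
\]
Let $c>0$. The eigenvalues at $(U,U',\mathsf H)=(1,0,0)$ are $-c$ and the two roots
of $d\mu^2+c\mu=f(1)$. The unstable manifold is therefore a curve. Near the
equilibrium it is a graph $U'=-\eta_c(U)$, $\mathsf H=H_c(U)$, which satisfies
\eqref{etaH}. For $(c,d)$ near $(c_*,1)$, these graphs are bounded in $C^2$ on a
fixed interval $[1-r,1+r]$, where $\eta_c'\le-\gamma$. As long as $U$ is monotone,
\begin{equation}\label{Hform}
\mathsf H(\xi)=\frac\eps d\int_{-\infty}^\xi e^{-\frac cd(\xi-s)}U'(s)\,ds,
\qquad\text{so}\qquad |\mathsf H|\le\frac{|\eps|}d|1-U|.
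\end{equation}
On the branch $U<1$ it follows that $s_-g_*\le g\le s_+g_*$, where
$s_\pm=1\pm|\eps|/d$. Hence $(e^{c\xi}U')'\le0$, and $U'<0$ as long as $U>0$. This
branch is thus a graph over an interval $(u_c,1)$. If $u_c>0$, then $u_c\le\theta$
and $\eta_c(u_c^+)=0$, and we extend $\eta_c$ by zero.

\step{2} Suppose that $\eta_i\ge0$, $\eta_i(1)=0$ and $(\eta_i^2/2)'=c_i\eta_i-g_i$
on $(0,1)$, with $0<c_1\le c_2$ and $g_1\ge g_2$. Then $\eta_1\ge\eta_2$, because
$\eta_1^2-\eta_2^2$ is nonincreasing wherever it is negative. Consider the open set
\[
\mathcal A=\{c>0:\ \eta_c(u)>cu\ \text{ for some }u\in(0,1)\}.
\]
We compare $\eta_c$ with $\sqrt{s_\pm}\,\eta_*$, which corresponds to the reaction
$s_\pm g_*$ and the speed $\sqrt{s_\pm}\,c_*$. Since $\eta_*\le c_*u$ and
$\eta_*'(0)=c_*$, the set $\mathcal A$ contains $(0,\sqrt{s_-}\,c_*)$ and does not
contain $\sqrt{s_+}\,c_*$. Let $c_d$ be the smallest positive number outside
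$\mathcal A$. Then $c_d\to c_*$ as $d\to1$. For any solution of \eqref{tw}, we have
$c>0$ and $U'+cU$ decreases to $0$. Hence $c\notin\mathcal A$ and $c\ge c_d$.

\step{3} Let $c\in\mathcal A$ be close to $c_d$. Since $cu-\eta_c$ is nondecreasing,
$\eta_c>cu$ for small $u$. At a point of $(0,\theta_0]$ where $\eta_c\ge cu/2$, we have
\begin{equation}\label{trap}
\eta_c'=c-g/\eta_c\ge c-4\nu/c\ge\tfrac34c .
\end{equation}
Thus $\eta_c\ge cu/2$ on $(0,\theta_0]$. Letting $c\uparrow c_d$, we find that
$u_{c_d}=0$ and that $\eta=\eta_{c_d}$ satisfies $c_du/2\le\eta\le c_du$ on
$(0,\theta_0]$. By \eqref{Hform}, this orbit solves \eqref{tw}.

Now \eqref{etasign} follows from \eqref{trap} and Step 1. Continuous dependence gives
$\eta\to\eta_*$, and hence the lower bound for $|\eta|$. By \eqref{etaH},
$|H'|\le C/u$. Since $f\le Cu^2$ and $|f'|\le Cu$, we get $|g|\le Cu^2$ and
$|g'|\le Cu$. Therefore $\eta'=c-g/\eta$ and $\eta''=(g\eta'-g'\eta)/\eta^2$ are
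bounded on $(0,1-r]$.
\end{proof}

We decrease $r$ so that $r\le1/3$, $\theta_0<1-r$, and
\[
\gamma u^2\le\Psi(u):=\int_0^u\eta(s)\,ds\le Cu^2\qquad\text{on }[0,1+r].
\]

\subsection{A uniform bound for the temperature}

We modify $f$ on $(M+4,\infty)$ so that it is a positive constant near infinity.
Then the solution is global, $u\ge0$, $0\le v\le1$ and $|\nabla v|\le C(1+t^{-1/2})$.
Lemma~\ref{lem:bound} shows that the modification has no effect. Note that
\begin{equation}\label{deplete}
u\ge\theta_1\ \text{ on }B(x,\rho)\times[t-\rho,t]\quad\Longrightarrow\quad
v(x,t)\le Ce^{-\gamma\rho}.
\end{equation}
Indeed, with $f_1=\inf_{[\theta_1,\infty)}f>0$ and $\gamma$ small, the function
$e^{-f_1(s-t+\rho)}+e^{\gamma(\sqrt{1+|y-x|^2}-\rho)}$ is a super-solution for
$v(y,s)$ in this cylinder.

Let $h_0=u_0+v_0-1$, so that $0\le h_0\le M\one_K$. By \eqref{heq},
\begin{equation}\label{duhamel}
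h=e^{t\Delta}h_0+\tilde h,\qquad \tilde h(x,t)=\eps\int_0^t\Theta(s)\,ds,\qquad
\Theta(s):=\big(\Delta e^{s\Delta}v(\cdot,t-s)\big)(x).
\end{equation}
We have $|\Theta(s)|\le C/s$. The bound on $\nabla v$ gives
$\int_0^{\min\{1,t\}}|\Theta|\le C$. In particular,
\begin{equation}\label{logbd}
|\tilde h|\le C|\eps|\log(2+t).
\end{equation}

\begin{lemma}\label{lem:bound}
For small $\eps_0$, we have $u\le M+4$.
\end{lemma}

\begin{proof}
It suffices to prove $\tilde h\le3$. Suppose that $\tilde h(x,t)>3$. Choose
$S\in(0,t)$ such that $\eps\int_S^t\Theta=2$. Then $S\ge4$ if $\eps_0$ is small. The
caloric function $\varphi(\cdot,s)=e^{(s-t+S)\Delta}\tilde h(\cdot,t-S)$ satisfies
$\varphi(x,t)=2$. It also satisfies $\varphi\le u$, since $u\ge\tilde h$ and $u$ is
supercaloric. Differentiating the kernel in \eqref{duhamel}, we obtain for
$s\in[t-S/2,t]$
\[
|\nabla\varphi|\le C|\eps|S^{-1/2},\qquad|\varphi_s|=|\Delta\varphi|\le C|\eps|S^{-1}.
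\]
Hence $u\ge1$ on $B(x,\sqrt S)\times[t-S/2,t]$. By \eqref{deplete},
$v\le Ce^{-\gamma\sqrt S}$ on $B(x,\sqrt S/2)\times[t-S/4,t]$. Therefore
\[
|\Theta(s)|\le Cs^{-1}\big(e^{-\gamma\sqrt S}+e^{-\gamma S/s}\big)
\qquad\text{for }1\le s\le S/4 .
\]
It follows that $\int_0^S|\Theta|\le C$ and $\tilde h(x,t)\le2+C|\eps|<3$, which is a
contradiction.
\end{proof}

By Schauder estimates, $u$ and $v$ are uniformly bounded in
$C^{3+\alpha,(3+\alpha)/2}$ for $t\ge1$. The next lemma transfers (S2) to the system.

\begin{lemma}\label{lem:cont}
\begin{itemize}
\item[(1)] Let $\varphi$ be igniting and let $S,\delta'>0$. There is $\delta>0$ such
that, if $u(\cdot,t)\ge\varphi(\cdot-x)$ and $h\ge-\delta$ on
$B(x,1/\delta)\times[t,t+S]$, then
$u(x+y,t+s)\ge w_\varphi(y,s)-\delta'$ for $|y|\le S$ and $0<s\le S$.
\item[(2)] For $0<\sigma<c_*$, there are $T_\sigma,\delta_\sigma>0$ such that, if
$u(\cdot,t)\ge\theta_0$ on $B(x,R)$ and $h\ge-\delta_\sigma$ on
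$\R^N\times[t,t+jT_\sigma]$ with $j\in\mathbb N$, then
$u(\cdot,t+jT_\sigma)\ge\theta_0$ on $B(x,R+\sigma jT_\sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{heq} and $h\ge-1$, the function $z=(w_\varphi-u(x+\cdot,t+\cdot))_+$
satisfies $z_s-\Delta z\le C(z+\delta+\one_{\{|y|\ge1/\delta\}})$ and vanishes at
$s=0$. This gives (1). For (2), take $\varphi=\theta_0\one_{B_R}$, choose $T_\sigma$
such that $w_\varphi(\cdot,T_\sigma)>\theta_0$ on $\overline B_{R+\sigma T_\sigma}$,
and iterate (1).
\end{proof}

\section{Structure of the burning region}

\subsection{Construction of the super-solution}\label{sec:super}

We first show that a scalar solution cannot advance at a speed close to $c_*$
without igniting.

\begin{proposition}\label{prop:slice}
There is $\beta\in[\frac9{10}c_*,c_*)$ with the following property. Let $0\le w\le1$
solve \eqref{scalar} for $t\le0$. Assume that $w(0,0)>0$ and
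$w\le C'e^{-k(\beta|t|-|x|)}$. Then $w(\cdot,t)\ge\theta_0$ on a ball of radius $R$
for some $t\le0$.
\end{proposition}

\begin{proof}
By compactness and the strong maximum principle, there is $m\in(\theta_0,1)$ such
that $w(x,t)\ge m$ implies $w(\cdot,t)\ge\theta_0$ on $B(x,R)$, for every ancient
solution with values in $[0,1]$. We assume that $w\le m$ and show that $w(0,0)=0$.

\step{1} Choose $\gamma\in(0,k]$ with $\eta_*\ge2\gamma u$ on $(0,m]$, and put
$\Lambda=1+\sup_{(0,m]}g_*/(\gamma u)^2$. Recall that $\eta_*'(0)>k$. For small $s>0$,
the function $\eta_*-se^{\Lambda u}$ meets $ku$ at a first point $u_s=O(s)$, and it
stays above $\gamma u$ on $[u_s,m]$. Define
\[
\tilde\eta(u)=\begin{cases}ku,&0<u\le u_s,\\ \eta_*(u)-se^{\Lambda u},&u_s\le u\le m.
\end{cases}
\]
On $(u_s,m]$ we have
\[
\tilde\eta'+\frac{g_*}{\tilde\eta}
=c_*-se^{\Lambda u}\Big(\Lambda-\frac{g_*}{\tilde\eta\,\eta_*}\Big)\le c_*-s .
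\]
On $(0,u_s)$ the left-hand side is at most $k+\nu/k\le c_*-s$. We fix such an
$s\le c_*/10$ and set $\beta=c_*-s/3$, $\beta'=c_*-2s/3$.

\step{2} Let $\Phi'=-\tilde\eta(\Phi)$ on $[0,\infty)$ with $\Phi(0)=m$. Then
$\Phi\in C^{1,1}$, and $\Phi$ is a multiple of $e^{-k\xi}$ for large $\xi$. Put
$\langle x\rangle=\sqrt{l^2+|x|^2}$ with $l=6N/s$. In the region
$\langle x\rangle\le\rho+\beta'|t|$, $t\le0$, consider
\[
\overline w(x,t)=\Phi\big(\rho+\beta'|t|-\langle x\rangle\big).
\]
By Step 1,
\[
\frac{\overline w_t-\Delta\overline w-g_*(\overline w)}{\tilde\eta(\overline w)}
\ge\frac s3-\frac Nl+\tilde\eta'(\overline w)\frac{l^2}{\langle x\rangle^2}
\qquad\text{a.e.}
\]
If $\overline w$ is small, then $\tilde\eta'(\overline w)\ge0$. Otherwise
$\langle x\rangle\ge\rho-C$. Hence $\overline w$ is a super-solution for all large
$\rho$. On the lateral boundary, $\overline w=m\ge w$. Since $\beta'<\beta$, we also
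have $\overline w\ge w$ at all sufficiently negative times. Thus
$w(0,0)\le\Phi(\rho-l)$, and we let $\rho\to\infty$.
\end{proof}

\subsection{The arrival time}

Let $\mathcal H=\{(y,s):s>0,\ u(y,s)\ge\theta_0\}\cup(K\times\{0\})$. Since
$u\le e^{Ct}e^{t\Delta}u_0$, this set is closed and $\dist(y,K)\le C(1+s)$ on it. We
define
\[
\tau(x)=\min_{(y,s)\in\mathcal H}\Big(s+\frac{|x-y|}\beta\Big),\qquad
\Omega_t=\{\tau\le t\},\qquad \Gamma(x)=\dist(x,K)-\beta\tau(x).
\]
The function $\tau$ is $1/\beta$-Lipschitz, the sets $\Omega_t$ are compact, and
$u(\cdot,t)<\theta_0$ outside $\Omega_t$.

\begin{lemma}\label{lem:cold}
We have
\begin{equation}\label{cold}
u+1-v\le Ce^{-k\dist(x,\Omega_t)}\le Ce^{-k\beta(\tau(x)-t)}.
\end{equation}
If $t\le\tau(x)+S$ with $S\ge0$, then
\begin{equation}\label{hcold}
|h(x,t)|\le C|\eps|\log(2+S)+Me^{-k(\dist(x,K)-\beta t)}.
\end{equation}
\end{lemma}

\begin{proof}
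Let $\rho=\dist(x,\Omega_t)>0$. In the cone $|y-x|<\rho+\beta(t-s)$, $0\le s\le t$, we
have $y\notin\Omega_s$. Thus $vf(u)\le\nu u$ in the cone, and $u=1-v=0$ on its base.
Since $k\beta\ge0.6c_*^2$ and $k^2<0.45c_*^2$, the function
\[
z(y,s)=(M+4)\exp\Big(k\big(\sqrt{l^2+|y-x|^2}-\rho-\beta(t-s)\big)\Big)
\]
satisfies $z_s-\Delta z\ge\nu z$ and $z_s-d\Delta z\ge\nu z$ for a large fixed $l$.
Hence $u\le z$, and then $1-v\le z$. This proves \eqref{cold}.

For $s\ge1$ we have $\min\{1,e^{-X}\}\le e^{-X/\sqrt s}$ for all real $X$. Since
$\Delta e^{s\Delta}$ annihilates constants, the Gaussian bound for its kernel gives,
for $a\in\{0,1\}$ and $\rho\ge0$,
\begin{equation}\label{kernel}
|v(y,t-s)-a|\le Ce^{-\gamma(\rho-|x-y|/\beta)}\ \text{ for all }y
\quad\Longrightarrow\quad|\Theta(s)|\le\frac Cse^{-\gamma\rho/\sqrt s}.
\end{equation}
By \eqref{cold}, this applies with $a=1$ and $\rho=s-S$ for $s\ge\max\{1,S\}$. Hence
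$\int_0^t|\Theta|\le C\log(2+S)$. Finally, $K$ lies in a half-space at distance
$\dist(x,K)$ from $x$, so $e^{t\Delta}h_0(x)\le Me^{k^2t-k\dist(x,K)}$. Since
$k\le\beta$, \eqref{hcold} follows.
\end{proof}

By interior estimates, for $t\ge1$ the bound \eqref{cold} also holds for the
derivatives of $u$ and $v$ of parabolic order at most three.

\begin{lemma}\label{lem:fire}
There are constants $L_0$ and $T$ such that, for small $\eps_0$,
\begin{equation}\label{fire}
u(\cdot,\tau(x)+T)\ge\theta_0\quad\text{on }\overline B(x,\beta T+1)
\end{equation}
whenever $\Gamma(x)\ge L_0$.
\end{lemma}

\begin{proof}
\step{1} We claim that there are $L_0$ and $T_0$ such that, for small $\eps_0$ and
$\Gamma(x)\ge L_0$, we have $u(\cdot,t)\ge\theta_0$ on $B(x,R)$ for some
$t\in[\tau(x),\tau(x)+T_0]$.

Otherwise there are solutions $(u_j,v_j)$ with $\eps_j\to0$, and points $x_j$ with
$\Gamma_j(x_j)\ge j$, for which the claim fails with $T_0=j$. Let $(y_j,s_j)$ attain the
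minimum which defines $\tau_j(x_j)$. Then $\tau_j(y_j)=s_j$ and
$\Gamma_j(y_j)\ge\Gamma_j(x_j)$. Hence $s_j\to\infty$ and $u_j(y_j,s_j)\ge\theta_0$.

We move $(y_j,s_j)$ to the origin. By \eqref{hcold}, $h_j\to0$ locally uniformly. So a
subsequence of $u_j$ converges to an entire solution $0\le w\le1$ of \eqref{scalar}.
By \eqref{cold}, Proposition~\ref{prop:slice} applies to $w$. Fix
$\sigma\in(\beta,c_*)$. By (S2), $w(\cdot,S)>\theta_0$ on $\overline B_{\sigma S}$ for
every large $S$. Fix such an $S$. If $|x_j-y_j|\ge\sigma S$ and $j$ is large, the point
at distance $\sigma S$ from $y_j$ on the segment $[y_j,x_j]$ gives
\[
\tau_j(x_j)\le s_j+S+\frac{|x_j-y_j|-\sigma S}\beta<\tau_j(x_j),
\]
which is absurd. Thus $x_j-y_j$ and $\tau_j(x_j)-s_j$ are bounded. Taking a larger $S$,
we find that $u_j(\cdot,s_j+S)\ge\theta_0$ on $B(x_j,R)$ for large $j$. This contradicts
the choice of $x_j$.

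\step{2} Let $\varphi=\theta_0\one_{B_R}$. By (S2), there is $T>T_0$ such that
$w_\varphi(y,s)>\theta_0$ for $|y|\le\beta T+1$ and $T-T_0\le s\le T$. We enlarge $L_0$
and decrease $\eps_0$. Then \eqref{hcold} allows us to apply
Lemma~\ref{lem:cont}(1) at the time found in Step 1.
\end{proof}

From now on we assume (A3) and \eqref{small}. In particular, $u>0$ for $t>0$.

\begin{proposition}\label{prop:width}
Property \eqref{fire} holds for all $x$ outside a bounded set. For large $t$ and all
$x$,
\begin{equation}\label{hot}
v\le Ce^{-\gamma(t-\tau(x))},\qquad
|h|\le\frac{C|\eps|}{\sqrt{1+|t-\tau(x)|}}+\frac{C'}{\sqrt t}.
\end{equation}
In particular, $|h|\le C\eps_0$ and $u\le1+r$ for large $t$.
\end{proposition}

\begin{proof}
\step{1} If $d\le1$, the kernel of $e^{dt\Delta}$ is at most $d^{-N/2}$ times the
kernel of $e^{t\Delta}$. Since $1-v_0\le u_0$, Duhamel's formula gives, as in
\cite{CQ08},
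\begin{equation}\label{kercomp}
1-v\le d^{-N/2}u .
\end{equation}
Thus $h\ge-C\eps_0$ for all times. If $d>1$, then \eqref{logbd} and \eqref{small} give
$h\ge-C\eps_0$ up to any fixed multiple of the time $1+D+t_0$.

Fix $\sigma\in(\beta,c_*)$, and $T_\psi$ such that $w_\psi(\cdot,T_\psi)>\theta_0$ on
$\overline B_R$. Let $p\in\partial K$, and let $n$ be an outer unit normal at $p$. By
Lemma~\ref{lem:cont}, in the above range of times,
\[
u(\cdot,t_0+T_\psi+jT_\sigma)\ge\theta_0\quad\text{on }B(x_p,R+\sigma jT_\sigma).
\]
Hence $x=p+(\sigma jT_\sigma-D)n$ satisfies $\Gamma(x)\ge L_0+2(\beta T+1)$ for some
$j\le C(1+D+t_0)$. By \eqref{fire}, $\Gamma(x+(\beta T+1)n)\ge\Gamma(x)+1$, and we can
iterate. Since $\Gamma$ is $2$-Lipschitz, $\Gamma\ge L_0$ on the whole ray beyond $x$.
These rays cover the complement of a bounded set.

\step{2} The function $u$ is supercaloric in $\{t>\tau(x)+T\}$. It is at least
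$\theta_0$ on the boundary of this region, except on a compact part. Comparison with
$\theta_0-C't^{-N/2}e^{-|x|^2/4t}$ shows that $u\ge\theta_1$ in the region for all $t$
larger than some $t_1$. Since $\tau\ge0$ is Lipschitz, \eqref{deplete} gives the bound
on $v$ for $t\ge2t_1$.

\step{3} Let $t$ be large and $S=t-\tau(x)$. We use \eqref{kernel} with $a=0$ for $s<S$
and with $a=1$ for $s\ge S$. This gives
\[
|\Theta(s)|\le Cs^{-1}e^{-\gamma|s-S|/\sqrt s}\qquad\text{for }1\le s\le t-2t_1 .
\]
The integral of the right-hand side over $(1,\infty)$ is at most $C(1+|S|)^{-1/2}$. The
interval $(t-2t_1,t)$ contributes at most $C'/t$. The interval $(0,1)$ contributes at
most $Ce^{-\gamma|S|}$, because $|\nabla v(y,t-s)|\le Ce^{-\gamma|t-\tau(y)|}$ by
interior estimates. Finally, $e^{t\Delta}h_0\le C't^{-N/2}$.
\end{proof}

\subsection{Local planarity of the front}

\begin{lemma}\label{lem:slide}
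Let $0\le w\le1$ be an entire solution of \eqref{scalar}. Assume that
\begin{equation}\label{class}
w\le Ce^{-k\beta(\tau_\infty(x)-t)},\qquad 1-w\le Ce^{-\gamma(t-\tau_\infty(x))}
\end{equation}
for some $1/\beta$-Lipschitz function $\tau_\infty$. Then $w_t\ge c_*|\nabla w|$.
\end{lemma}

\begin{proof}
Fix $p\in\R^N$ with $|p|<c_*$, and put $w^s(x,t)=w(x+sp,t+s)$. It suffices to prove that
$w^s\ge w$ for all $s\ge0$. If $w(x,t)\ge\theta_0$, then \eqref{class} gives
$w(\cdot,t+C)\ge\theta_0$ on $B(x,R)$. Hence, by (S2),
\begin{equation}\label{far}
w^s\to1\quad\text{uniformly on }\{w\ge\theta_0\}\quad\text{as }s\to\infty .
\end{equation}
Choose $\theta_0<\theta_2<\theta_3<1$ with $g_*'\le-\gamma$ on $[\theta_2,1]$. We claim
that
\begin{equation}\label{reduce}
w^s\ge\min\{w,\theta_2\}\ \text{ on }\{w\ge\theta_0\}\quad\Longrightarrow\quad
w^s\ge w\ \text{ everywhere}.
\end{equation}
Indeed, the set $\{w>w^s\}$ is then the disjoint union of two open sets
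$D_0\subset\{w<\theta_0\}$ and $D_1\subset\{w^s\ge\theta_2\}$. The continuous functions
$z_i=(w-w^s)\one_{D_i}$ satisfy, in the weak sense,
\[
(\partial_t-\Delta)z_1\le-\gamma z_1,\qquad(\partial_t-\Delta)z_0\le\nu z_0 .
\]
Since $z_1$ is bounded, $z_1=0$. Since $z_0\le w$, we have at any fixed point
\[
z_0(x,t)\le e^{\nu S}\big(e^{S\Delta}w(\cdot,t-S)\big)(x)
\le C'(1+S)^{N}e^{(\nu+k^2-k\beta)S}\to0\quad\text{as }S\to\infty .
\]
This proves \eqref{reduce}.

By \eqref{far} and \eqref{reduce}, the number
$s_*=\inf\{s\ge0:w^{s'}\ge w\text{ for all }s'\ge s\}$ is finite. Suppose that $s_*>0$.
The infimum of $w^{s_*}-w$ over $\{\theta_0\le w\le\theta_3\}$ must be zero, for
otherwise \eqref{reduce} would apply to all $s$ near $s_*$. Translating along a
minimizing sequence, we obtain a solution $\hat w$ of the class \eqref{class} with
$\hat w^{s_*}\ge\hat w$ and $\hat w^{s_*}(0,0)=\hat w(0,0)\in[\theta_0,\theta_3]$. By the
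strong maximum principle, $\hat w(-js_*p,-js_*)=\hat w(0,0)$ for all $j\in\mathbb N$. This
contradicts \eqref{far} for $\hat w$.
\end{proof}

\begin{proposition}\label{prop:flat}
Let $L_1=c_*T+1$. For every $\kappa>0$ there is $\delta>0$ such that the following holds
for small $\eps_0$ and large $t$. If $|e|=1$ and
$|u_t+c\,e\cdot\nabla u|(x,t)\le2\delta$, then
\begin{itemize}
\item[(1)] $|\nabla u+\eta(u)e|(x,t)\le\kappa$;
\item[(2)] if moreover $\tau(x)=t$, then $u(x',t)>\theta_0$ for all $x'$ with
$|x'-x|\le3L_1+2$ and $(x'-x)\cdot e\le-L_1$.
\end{itemize}
\end{proposition}

\begin{proof}
Otherwise there are counterexamples $(u_j,x_j,t_j,e_j)$ with $\delta_j,\eps_j\to0$ and
$e_j\to e$, in which $t_j$ may be taken as large as we like. We move $(x_j,t_j)$ to the
origin. By \eqref{cold} and Proposition~\ref{prop:width}, a subsequence converges, with
its first derivatives, to an entire solution $w$ of \eqref{scalar}. If
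$t_j-\tau_j(x_j)\to\pm\infty$, then $w$ is $1$ or $0$, so that (1) holds for large $j$ and
(2) is void. Otherwise we may assume that $w$ satisfies \eqref{class}.

By Lemma~\ref{lem:slide},
\[
w_t+c_*e\cdot\nabla w\ge c_*(|\nabla w|+e\cdot\nabla w)\ge0 .
\]
The left-hand side solves the linearized equation and vanishes at the origin. Hence it
vanishes for $t\le0$, and $\nabla w=-|\nabla w|e$ there. Consequently $w$ is a function of
$x\cdot e-c_*t$ for $t\le0$, and by uniqueness for all $t$. By \eqref{class}, it is a
translate of $U_*$. Thus (1) holds for large $j$. If $\tau_j(x_j)=t_j$, then \eqref{fire}
gives $w(0,T)\ge\theta_0$. So $w(x',0)>\theta_0$ for $x'\cdot e<-c_*T$, and (2) holds for
large $j$. This is a contradiction.
\end{proof}

\section{A coercivity inequality}

Fix a unit vector $e$. We use the coordinates $\xi=x\cdot e-ct$ and
$y\in e^\perp\simeq\R^{N-1}$, and write
\[
\langle\varphi_1,\varphi_2\rangle_y=\int_\R e^{c\xi}\varphi_1\varphi_2\,d\xi,\qquad
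\langle\varphi_1,\varphi_2\rangle=\int_{\R^{N-1}}\langle\varphi_1,\varphi_2\rangle_y\,dy,
\]
with norms $\|\cdot\|_y$ and $\|\cdot\|$. If $N=1$, then $\R^{N-1}$ is a single point.
Since $2k>c$, the decay \eqref{cold} justifies all the integrations by parts below. We
abbreviate $\eta(u),\eta'(u),\eta''(u)$ to $\eta,\eta',\eta''$, and put
\[
W=\nabla u+\eta e,\qquad Q=u_\xi+\eta,\qquad Z=u_t+c\,e\cdot\nabla u,
\]
\[
\cN_1=u_{\xi\xi}+cu_\xi+g(u)=Q_\xi+(c-\eta')Q,\qquad \cN=\cN_1+\Delta_yu .
\]
Thus $Z$ is the time derivative of $u$ in the moving frame, and
\begin{equation}\label{Zeq}
Z=\cN+\cR,\qquad\cR:=f(u)\big(h-H(u)\big).
\end{equation}
For large $t$ we have $|\cR|\le C\eps_0$. We also note the identity
\begin{equation}\label{adj}
\langle\varphi,\cN_1\rangle_y=-\langle\varphi_\xi+\eta'\varphi,Q\rangle_y .
\end{equation}

\begin{proposition}\label{prop:coer}
There is $\lambda_0>0$ such that, for small $\eps_0$ and large $t$,
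\[
\|Q\|+\lambda\|u\|\le C\|\cN+\lambda\eta\|
\qquad\text{for all }\lambda\in[0,\lambda_0]\text{ and all }e .
\]
\end{proposition}

\subsection{An inequality for nonnegative functions}

\begin{lemma}\label{lem:pos}
Let $\mu\ge0$. Let $0\le\varphi\in C^2(\R^{N-1})$ decay exponentially together with its
derivatives. Then
\[
\mu\|\varphi\|_{L^2}+\big\||\nabla\varphi|^2/\varphi\big\|_{L^2(\{\varphi>0\})}
\le C\|\Delta\varphi+\mu\varphi\|_{L^2}.
\]
\end{lemma}

\begin{proof}
We may assume $N\ge2$. To bound the first term, we scale so that $\mu=1$. Let $P$ be the
Poisson kernel on $\R^{N-1}$ at a height $\rho$ so large that $|\Delta P|\le P/2$. Then
\[
P*(\Delta\varphi+\varphi)\ge\tfrac12P*\varphi\ge0,\qquad\text{so}\qquad
\|P*\varphi\|_{L^2}\le2\|\Delta\varphi+\varphi\|_{L^2}.
\]
Since $\widehat P(\zeta)=e^{-\rho|\zeta|}$ and
$e^{-\rho|\zeta|}+|1-|\zeta|^2|\ge\gamma$, Plancherel's theorem bounds $\|\varphi\|_{L^2}$.

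For every $\mu\ge0$ it follows that
$\|D^2\varphi\|_{L^2}=\|\Delta\varphi\|_{L^2}\le C\|\Delta\varphi+\mu\varphi\|_{L^2}$.
Integrating the divergence of $|\nabla\varphi|^2\nabla\varphi/(\varphi+s)$ with $s>0$, we get
\[
\int\frac{|\nabla\varphi|^4}{(\varphi+s)^2}
\le C\int\frac{|\nabla\varphi|^2}{\varphi+s}|D^2\varphi| .
\]
We apply the Cauchy--Schwarz inequality and let $s\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:coer}}

Put $F=\cN+\lambda\eta$. Let $\kappa>0$ be a small constant, to be fixed at the end.
Constants $C$ do not depend on $\kappa$, whereas constants $C_\kappa$ may.

\step{1} We divide the lines parallel to $e$ into good and bad ones. Define
\[
a(y)=\max_{(\xi',y')\in\Omega_t}\Big(\xi'-\frac{|y-y'|}2\Big),\qquad A(y)=e^{ca(y)/2}.
\]
The distance from $(\xi,y)$ to $\Omega_t$ is at least $2(\xi-a(y))/\sqrt5$. Hence
\begin{equation}\label{tail}
u+|\nabla u|+|D^2u|\le Ce^{-k'(\xi-a(y))_+},\qquad k':=2k/\sqrt5>0.55\,c .
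\end{equation}
In particular, these functions have norm at most $CA$ on each line.

Choose $\kappa'\in(0,\kappa]$ small and $L\ge L_1+1$ large, depending on $\kappa$, so that
by \eqref{tail}
\begin{equation}\label{choice}
|W(\xi,y)|\le\kappa'\ \text{ for all }\xi\ge a(y)-L\quad\Longrightarrow\quad
\|W\|_y\le\kappa A .
\end{equation}
Let $\delta$ be given by Proposition~\ref{prop:flat} for $\kappa'$. We call a point
\emph{bad} if $|F|\ge\delta$ there. By \eqref{Zeq}, if $\lambda_0$ and $\eps_0$ are small,
then $|Z|\le2\delta$ at all other points. Define
\[
b(y)=\sup_{(\xi',y')\text{ bad}}\Big(\xi'-\frac{|y-y'|}2\Big)\in[-\infty,\infty),
\qquad B(y)=e^{cb(y)/2}.
\]
Since $F$ is uniformly Lipschitz, $|F|\ge\delta/2$ on a ball of radius $\gamma\delta$ around
each bad point. Therefore
$B(y)^2\le C_\kappa\iint e^{-c|y-y'|/2}e^{c\xi'}F^2\,d\xi'dy'$, and
\begin{equation}\label{B}
\|B\|_{L^2(\R^{N-1})}\le C_\kappa\|F\| .
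\end{equation}
Let $\mathcal G=\{a>b+L\}$ and $\mathcal G'=\{a>b+L+3\}$. Outside $\mathcal G'$ we have
$A\le C_\kappa B$. By \eqref{tail} and \eqref{B}, those lines contribute at most
$C_\kappa\|F\|$ to each of the norms below.

\step{2} We describe $u$ on a line $y\in\mathcal G$. The points with $\xi>b(y)$ are not bad.
Hence Proposition~\ref{prop:flat}(1) and \eqref{choice} give
\begin{equation}\label{Wsmall}
|W|\le\kappa\ \text{ for }\xi>b,\qquad\|W\|_y\le\kappa A .
\end{equation}
Let $(\xi',y')$ attain $a(y)$. This point lies on $\partial\Omega_t$, so $\tau=t$ there. It is
not bad, because $b(y)<a(y)$. Thus Proposition~\ref{prop:flat}(2) applies to it.

Suppose that $|y-y'|>2L_1+2$. Let $y''$ be the point of the segment $[y',y]$ at distance
$2L_1+2$ from $y'$. Then $(\xi'-L_1,y'')\in\Omega_t$, which gives $a(y)\ge a(y)+1$. Hence
$|y-y'|\le2L_1+2$, and $u(\xi'-L_1,y)>\theta_0$. Since $\xi'\ge a$ and $u<\theta_0$ for
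$\xi>a$, the last point $\xi_0$ of the line at which $u=\theta_0$ belongs to $[a-L_1,a]$.
Consequently the quantities
\[
m(y)=\|\eta\|_y^2,\qquad i(y)=\int_\R e^{c\xi}\Psi(u)\,d\xi
\]
lie between $\gamma A^2$ and $CA^2$.

For small $\kappa$, \eqref{Wsmall} gives $u_\xi\le-\gamma$ wherever $\xi>b$ and
$\theta_0\le u\le1-r$. So $u\ge1-r$ on $(b,\xi_0-C)$. By \eqref{etasign},
\begin{equation}\label{dich}
\eta'-\frac c2\ge\frac c4\ \text{ on }(\xi_0,\infty),\qquad
\eta'-\frac c2\le-\frac c2\ \text{ on }(b,\xi_0-C).
\end{equation}

\step{3} We prove two estimates on a line $y\in\mathcal G$. The function $Y=e^{c\xi/2}Q$
solves
\[
Y_\xi-\Big(\eta'-\frac c2\Big)Y=e^{c\xi/2}\cN_1,\qquad Y(+\infty)=0,\qquad|Y(b)|\le CB .
\]
We integrate from $+\infty$ down to $\xi_0$, and from $b$ up to $\xi_0$. By \eqref{dich},
both kernels decay exponentially. The half-line $\xi<b$ contributes at most $CB$ to the norm.
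Hence
\begin{equation}\label{gap}
\|Q\|_y\le C\big(\|\cN_1\|_y+B\big).
\end{equation}

Next, write $\nabla_yu=\alpha(y)\eta+q$, where $\alpha\in\R^{N-1}$ and
$\langle q,\eta\rangle_y=0$. By \eqref{Wsmall},
\begin{equation}\label{qsmall}
|\alpha|\le C\kappa,\qquad\|q\|_y\le\kappa A,\qquad|q|\le C\kappa\ \text{ for }\xi>b .
\end{equation}
Choose $\tilde\alpha$ so that $\tilde q=\nabla_yu-\tilde\alpha\eta$ vanishes at $\xi_0$. Then
$|\tilde\alpha|\le C$, and $Y=e^{c\xi/2}\tilde q$ solves
\[
Y_\xi+\Big(\eta'-\frac c2\Big)Y=e^{c\xi/2}\big(\nabla_yQ-\tilde\alpha\eta'Q\big),
\qquad Y(\xi_0)=0 .
\]
This time we integrate away from $\xi_0$, and the kernels again decay by \eqref{dich}. Since
$\|q\|_y\le\|\tilde q\|_y$, we obtain
\begin{equation}\label{qbd}
\|q\|_y\le C\big(\|\nabla_yQ\|_y+\|Q\|_y+B\big).
\end{equation}

\step{4} We estimate $Q$. Put
\[
\mathcal X=\Big(\int_{\mathcal G}(\lambda+|\alpha|^2)^2A^2\,dy\Big)^{1/2},\qquad
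\mathcal Y=\|Q\|+\|\nabla_yQ\| .
\]
Both are finite, since $A$ decays exponentially. By Step 1,
\begin{equation}\label{lamu}
\lambda\|u\|+\|\cN\|\le C\mathcal X+C_\kappa\|F\| .
\end{equation}
By \eqref{qsmall}, $\||\nabla_yu|^2\|_y\le C(|\alpha|^2A+\kappa\|q\|_y+B)$ on $\mathcal G$.
With \eqref{qbd}, this gives
\[
\big\||\nabla_yu|^2\big\|\le C\mathcal X+C\kappa\mathcal Y+C_\kappa\|F\| .
\]
Since $(\Delta_yu)_\xi+\eta'\Delta_yu=\Delta_yQ-\eta''|\nabla_yu|^2$, identity \eqref{adj}
yields
\[
\langle\cN,\cN_1\rangle=\|\cN_1\|^2+\|\nabla_yQ\|^2+\langle\eta''|\nabla_yu|^2,Q\rangle .
\]
Together with \eqref{gap}, it follows that
$\mathcal Y^2\le C\|\cN\|^2+C\||\nabla_yu|^2\|\,\mathcal Y+C_\kappa\|F\|^2$. For small
$\kappa$ we conclude that
\begin{equation}\label{YX}
\mathcal Y\le C\mathcal X+C_\kappa\|F\| .
\end{equation}

\step{5} We estimate $\mathcal X$ by means of $\omega=\sqrt i$. Let $y\in\mathcal G$. We write
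one factor $\eta$ as $Q-u_\xi$, integrate by parts, and use \eqref{Wsmall}. This gives
\[
m=ci+O(\kappa A^2),\qquad\langle\eta'\eta,\eta\rangle_y=\frac c2m+O(\kappa A^2).
\]
We have $\nabla_yi=\alpha m$. Since $\Delta_yu=F-\lambda\eta-\cN_1$, identity \eqref{adj} with
$\varphi=\eta$ gives
\[
\Delta_yi=\langle\eta,F\rangle_y-\lambda m+\langle\eta'Q,Q\rangle_y
+\langle\eta',|\nabla_yu|^2\rangle_y .
\]
Furthermore, by \eqref{qsmall},
\[
\langle\eta',|\nabla_yu|^2\rangle_y=\frac c2|\alpha|^2m
+O\big(\kappa|\alpha|^2A^2+\kappa A\|q\|_y\big),\qquad
\frac{|\nabla_yi|^2}{2i}=\frac c2|\alpha|^2m+O\big(\kappa|\alpha|^2A^2\big).
\]
The two main terms cancel in $2\omega\Delta_y\omega=\Delta_yi-|\nabla_yi|^2/(2i)$. Hence
\begin{equation}\label{omega}
\Big|\Delta_y\omega+\frac{c\lambda}2\omega\Big|
\le C\|F\|_y+C\kappa\big((\lambda+|\alpha|^2)A+\|Q\|_y+\|q\|_y\big).
\end{equation}
We also have $|\nabla_y\omega|^2/\omega\ge\gamma|\alpha|^2A$ and
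$|\nabla_y\omega|+|D^2_y\omega|\le CA$ on $\mathcal G$.

The function $a-b$ is $1$-Lipschitz or identically $+\infty$. So there is a smooth cut-off
$0\le\chi\le1$, supported in $\mathcal G$ and equal to $1$ on $\mathcal G'$, with
$|\nabla\chi|+|D^2\chi|\le C$. We apply Lemma~\ref{lem:pos} to $\chi\omega$ with
$\mu=c\lambda/2$. By \eqref{omega}, \eqref{qbd} and Step 1,
\[
\mathcal X\le C\kappa(\mathcal X+\mathcal Y)+C_\kappa\|F\| .
\]
We combine this with \eqref{YX} and fix $\kappa$ small. Then
$\mathcal X+\mathcal Y\le C\|F\|$, and \eqref{lamu} completes the proof. \qed

\section{Spreading speed and convergence}

In this section all time derivatives are taken in the moving frame and $t$ is large. No
constant and no time threshold depends on $e$.

\subsection{The enthalpy flux}

We measure the coupling by $J=dh_\xi+ch-\eps u_\xi$, which vanishes on the traveling wave.

\begin{lemma}\label{lem:J}
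We have
\[
\|\cR\|\le C\|J\|+C|\eps|\|Q\|,\qquad
\frac d{dt}\|J\|^2\le-\gamma\|J\|^2+C\eps^2\big(\|Z\|^2+\|\cN\|^2+\|Q\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $\cK\varphi(\xi)=d^{-1}\int_{-\infty}^\xi e^{-\frac cd(\xi-s)}\varphi(s)\,ds$. This operator
inverts $d\partial_\xi+c$ on bounded functions. It is bounded for $\|\cdot\|_y$, since $d<2$.
Put $\rho=h-H(u)$. By \eqref{etaH} and \eqref{etabd},
\[
d\rho_\xi+c\rho=J+\big(\eps-dH'(u)\big)Q,\qquad|\eps-dH'(u)|\le C|\eps|/u .
\]
Since $h=\cK(J+\eps u_\xi)$, we also have $|\rho|\le\cK|J|+C|\eps|$.

Fix a point $\xi_2$ on a line, and let $s=u(\xi_2)$. Let $\xi_1$ be the last point to the left of
$\xi_2$ at which $u=s/2$, or $\xi_1=-\infty$ if there is none. Integrating over $(\xi_1,\xi_2)$,
we get
\[
|\rho(\xi_2)|\le\cK|J|(\xi_2)+\frac{C|\eps|}s\cK|Q|(\xi_2)+C|\eps|e^{-\frac cd(\xi_2-\xi_1)}.
\]
If $\xi_1$ is finite, then $u$ rises from $s/2$ to $\min\{s,1\}\ge3s/4$ within
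$[\xi_1,\xi_2]$. Since $u_\xi\le Q$ where $u\le1$, we have $\int_{\xi_1}^{\xi_2}|Q|\ge s/4$. So
the last term is bounded by a multiple of the second one. As $f(s)\le Cs$, it follows that
$|\cR|\le C\cK|J|+C|\eps|\cK|Q|$. This proves the first inequality.

By \eqref{heq}, $(\partial_t-d\Delta-c\partial_\xi)h=-\eps\Delta u$. Hence
\[
J_t=d\Delta J+cJ_\xi-\eps\big(Z_\xi+c\Delta_yu\big),\qquad
\Delta_yu=\cN-Q_\xi-(c-\eta')Q .
\]
The identity $\langle J,J_\xi\rangle=-\frac c2\|J\|^2$ implies $\|J_\xi\|\ge\frac c2\|J\|$. We
take the product with $J$ and integrate by parts to obtain
\[
\frac12\frac d{dt}\|J\|^2\le-d\|\nabla J\|^2+\frac{\eps c^2}2\|J\|^2
+C|\eps|\|\nabla J\|\big(\|Z\|+\|\cN\|+\|Q\|\big).
\]
The second inequality follows.
\end{proof}

\subsection{The monotone quotient}

Let $E=\frac12\|W\|^2$ and $I=\iint e^{c\xi}\Psi(u)\,d\xi\,dy$. Then $I$ is comparable to
$\|u\|^2$. Since $\cN=\operatorname{div}W+(c-\eta')Q$, we have
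$\langle W,\nabla\varphi+\eta'\varphi e\rangle=-\langle\cN,\varphi\rangle$. We take $\varphi=Z$
and $\varphi=u_\xi$, and differentiate $\Psi(u)$ in $t$ and $\xi$. This gives
\begin{equation}\label{ident}
E'=-\langle\cN,Z\rangle,\qquad I'=\langle\eta,Z\rangle,\qquad
\langle\cN,u_\xi\rangle=cE,\qquad\langle\eta,u_\xi\rangle=-cI .
\end{equation}
Let $F=\cN+\lambda\eta$ with $0\le\lambda\le\lambda_0$. By Proposition~\ref{prop:coer} and
Lemma~\ref{lem:J},
\begin{equation}\label{all}
\|Q\|+\|\cN\|+\lambda\sqrt I\le C\|F\|,\qquad\|Z\|\le C\big(\|F\|+\|J\|\big),
\end{equation}
and $\|\cR\|\le C\|J\|+C|\eps|\|F\|$. We can therefore fix a large constant $\mu$, and then
decrease $\eps_0$, so that
\begin{equation}\label{absorb}
|\langle F,\cR\rangle|+\mu\frac d{dt}\|J\|^2\le\frac14\|F\|^2-2\|J\|^2 .
\end{equation}
We define
\[
\cE=E+\mu\|J\|^2,\qquad\lambda(t)=\cE(t)/I(t).
\]

\begin{proposition}\label{prop:mono}
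For small $\eps_0$ and large $t$, the function $F=\cN+\lambda(t)\eta$ satisfies \eqref{all}, and
\begin{equation}\label{mono}
I\lambda'\le-\tfrac12\|F\|^2-\|J\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
\step{1} We prove \eqref{mono} when $\lambda(t)$ is small. By \eqref{ident},
\[
I\lambda'=\cE'-\lambda I'=-\langle F,Z\rangle+\mu\frac d{dt}\|J\|^2,\qquad
\langle F,u_\xi\rangle=c(E-\lambda I)=-c\mu\|J\|^2 .
\]
We insert $Z=F-\lambda Q+\lambda u_\xi+\cR$ and obtain
\[
I\lambda'=-\|F\|^2+\lambda\langle F,Q\rangle+c\mu\lambda\|J\|^2
-\langle F,\cR\rangle+\mu\frac d{dt}\|J\|^2 .
\]
By \eqref{all} and \eqref{absorb}, there is a constant $\lambda_1\in(0,\lambda_0]$ such that
\eqref{mono} holds whenever $\lambda(t)\le\lambda_1$. In particular, once $\lambda<\lambda_1$,
this remains true for all later times.

\step{2} We show that $\lambda$ falls below $\lambda_1$. Let $t_2$ be a time after which all the
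preceding estimates hold. Using \eqref{absorb} with $F=\cN$, we find
\[
\cE'\le-\tfrac12\|\cN\|^2-\|J\|^2\qquad\text{for }t\ge t_2 .
\]
Suppose that $\lambda\ge\lambda_1$ on $[t_2,t_3]$. On this interval,
$\|u_\xi\|\le\|Q\|+\|\eta\|\le C\sqrt\cE$. By \eqref{ident}, $E\le C\|\cN\|\sqrt\cE$, and so
$\cE\le C(\|\cN\|^2+\|J\|^2)$. Hence
\[
I(t)\le\cE(t)/\lambda_1\le C'e^{-\gamma_0t}\qquad\text{on }[t_2,t_3],
\]
where $\gamma_0>0$ does not depend on $\eps_0$.

Choose $\sigma<c_*$, and then $\eps_0$, such that $c(c-\sigma)<\gamma_0$ and
$h\ge-\delta_\sigma$ for large $t$. By \eqref{hot}, $u\ge\theta_0$ on $B_R$ for large $t$. By
Lemma~\ref{lem:cont}(2), $I(t)\ge e^{-c(c-\sigma)t}/C'$ along an arithmetic progression of
times. Thus $t_3\le C'$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

By \eqref{all} and \eqref{mono}, we have for large $t$
\begin{equation}\label{two}
\lambda'\le-\gamma\lambda^2,\qquad\|Z\|^2/I\le-C\lambda' .
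\end{equation}
The first inequality gives $\lambda(t)\le C/t$ for large $t$. Since
$|(\log I)'|\le C\|Z\|/\sqrt I$, the second one gives
\[
\int_t^{2t}|(\log I)'|\le C\sqrt{t\lambda(t)}\le C .
\]
Summing over dyadic intervals, we obtain, uniformly in $e$,
\begin{equation}\label{logI}
|\log I(t)|\le C\log t\qquad\text{for large }t .
\end{equation}

Let $x$ be a point of $\Omega_t$ of maximal norm, and let $e=x/|x|$. Then $\tau(x)=t$, and
\eqref{fire} gives $I(t+T)\ge\gamma e^{c(|x|-ct)}$. By \eqref{logI},
\begin{equation}\label{outer}
\Omega_t\subset B(0,ct+C\log t).
\end{equation}
Now let $e$ be arbitrary, and let $x_e$ maximize $x\cdot e$ over $\Omega_t$. By \eqref{tail} and
\eqref{outer},
\[
I(t)\le C\int A^2\,dy\le Ct^{N-1}e^{c(x_e\cdot e-ct)} .
\]
Hence, by \eqref{logI},
\begin{equation}\label{inner}
x_e\cdot e\ge ct-C\log t .
\end{equation}
From \eqref{outer} and \eqref{inner} we get $|x_e-cte|^2\le Ct\log t$. Since $\tau$ is Lipschitz,
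$\tau(cte)\le t+C\sqrt{t\log t}$. In other words,
\begin{equation}\label{tau}
\tau(x)\le\frac{|x|}c+C\sqrt{|x|\log|x|}\qquad\text{for large }|x| .
\end{equation}

After enlarging $C$, the first line of \eqref{spread} follows from \eqref{outer} and
\eqref{cold}, and the second from \eqref{tau} and \eqref{hot}. The first line gives the upper
bound in \eqref{support}. By \eqref{hot}, $u(\cdot,t)\ge1/2$ on $\Omega_{t-C}$, so \eqref{inner}
gives the lower bound. \qed

\subsection{Proof of Theorem \ref{th2}}

By symmetry it suffices to treat $e=1$. Now $W=Q$, so \eqref{all} gives
$\cE\le C(\|F\|^2+\|J\|^2)$. By \eqref{mono}, $\lambda'\le-\gamma\lambda$. By \eqref{two},
\[
\int_t^{t+1}\frac{\|Z\|}{\sqrt I}\le C\sqrt{\lambda(t)}\le C'e^{-\gamma t}.
\]
Hence $I$ has a positive finite limit. Moreover, $\|Q\|$ and $\|J\|$ decay exponentially, and $u$
converges exponentially in the norm $\|\cdot\|$ to some $u_\infty\ne0$. The limit solves
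$u_\infty'=-\eta(u_\infty)$ and has finite norm. Thus $u_\infty=U(\cdot-x_+)$ for some $x_+$.
The identities
\[
(u-u_\infty)_\xi=Q-\eta(u)+\eta(u_\infty),\qquad
h-H(u_\infty)=\cK\big(J+\eps(u-u_\infty)_\xi\big)
\]
show that $\|v-V(\cdot-x_+)\|$ also decays exponentially.

A function $\varphi$ with $|\varphi|+|\varphi_\xi|\le C$ satisfies
$|\varphi(\xi)|^3\le Ce^{-c\xi}\|\varphi\|^2$. So there is $\delta\in(0,c)$ such that
$(u,v)-(U,V)(\cdot-x_+)$ is exponentially small, uniformly for $x\ge(c-\delta)t$. For
$0\le x\le(c-\delta)t$ and large $t$, \eqref{tau} gives $t-\tau(x)\ge\delta t/(2c)$. There
$(u,v)=(1,0)+O(t^{-1/2})$ by \eqref{hot}, while the wave is exponentially close to $(1,0)$. \qed

\subsection{Proof of Corollary \ref{cor}}

In case (1), assumption (A3) holds with $\psi=\theta_0\one_{B_R}$, $x_p=0$, and some $t_0$ and
$D$.

In case (2), \eqref{kercomp} gives $u_t\ge\Delta u+(1-d^{-N/2}u)u^2$. We use the hair-trigger
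effect \cite{AW}: if a monostable reaction is bounded below by a positive multiple of
$w^{1+2/N}$ near $0$, then every nonzero solution with values between its two zeros converges
locally uniformly to the positive zero. Since $N\le2$, we get $\liminf_{t\to\infty}u\ge d^{N/2}$
locally uniformly, and (A3) holds as in case (1).

In case (3), choose $R_1$ such that $\psi=\theta'\one_{B_{R_1}}$ is igniting. Then (A3) holds with
$t_0=0$ and $D=R_1$, whatever the radius of $K$. So \eqref{small} holds if $\eps_1$ is small. \qed

\begin{thebibliography}{99}

\bibitem{AHR} J. An, C. Henderson, and L. Ryzhik, Quantitative steepness, semi-FKPP reactions,
and pushmi-pullyu fronts, Arch. Ration. Mech. Anal., 247 (2023), 88.

\bibitem{AW} D. G. Aronson and H. F. Weinberger, Multidimensional nonlinear diffusion arising in
population genetics, Adv. Math., 30 (1978), 33--76.

\bibitem{ACR} M. Avery, P. Carter, and B. de Rijk, Selection of pushed pattern-forming fronts in
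the FitzHugh--Nagumo system, arXiv:2603.24851.

\bibitem{BCM} N. J. Balmforth, R. V. Craster, and S. J. A. Malham, Unsteady fronts in an
autocatalytic system, Proc. R. Soc. Lond. A, 455 (1999), 1401--1433.

\bibitem{BH} H. Berestycki and F. Hamel, Generalized transition waves and their properties,
Comm. Pure Appl. Math., 65 (2012), 592--648.

\bibitem{BNS} H. Berestycki, B. Nicolaenko, and B. Scheurer, Traveling wave solutions to
combustion models and their singular limits, SIAM J. Math. Anal., 16 (1985), 1207--1242.

\bibitem{BN1} J. Billingham and D. J. Needham, The development of travelling waves in quadratic
and cubic autocatalysis with unequal diffusion rates. I, Philos. Trans. R. Soc. Lond. A, 334
(1991), 1--24.

\bibitem{BN2} J. Billingham and D. J. Needham, The development of travelling waves in quadratic
and cubic autocatalysis with unequal diffusion rates. II, Philos. Trans. R. Soc. Lond. A, 336
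(1991), 497--539.

\bibitem{CQ07} X. Chen and Y. Qi, Sharp estimates on minimum travelling wave speed of reaction
diffusion systems modelling autocatalysis, SIAM J. Math. Anal., 39 (2007), 437--448.

\bibitem{CQ08} X. Chen and Y. Qi, Propagation of local disturbances in reaction diffusion systems
modeling quadratic autocatalysis, SIAM J. Appl. Math., 69 (2008), 273--282.

\bibitem{CX} P. Collet and J. Xin, Global existence and large time asymptotic bounds of $L^\infty$
solutions of thermal diffusive combustion systems on $\R^n$, Ann. Scuola Norm. Sup. Pisa, 23
(1996), 625--642.

\bibitem{FM} P. C. Fife and J. B. McLeod, The approach of solutions of nonlinear diffusion
equations to travelling front solutions, Arch. Ration. Mech. Anal., 65 (1977), 335--361.

\bibitem{FG} S. Focant and Th. Gallay, Existence and stability of propagating fronts for an
autocatalytic reaction-diffusion system, Phys. D, 120 (1998), 346--368.

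\bibitem{GR} Th. Gallay and E. Risler, A variational proof of global stability for bistable
travelling waves, Differential Integral Equations, 20 (2007), 901--926.

\bibitem{GLS} A. Ghazaryan, Y. Latushkin, and S. Schecter, Stability of traveling waves for a class
of reaction-diffusion systems that arise in chemical reaction models, SIAM J. Math. Anal., 42
(2010), 2434--2472.

\bibitem{HLV} M. A. Herrero, A. A. Lacey, and J. J. L. Vel\'azquez, Global existence for
reaction-diffusion systems modelling ignition, Arch. Ration. Mech. Anal., 142 (1998), 219--251.

\bibitem{HPSS} D. Horv\'ath, V. Petrov, S. K. Scott, and K. Showalter, Instabilities in propagating
reaction-diffusion fronts, J. Chem. Phys., 98 (1993), 6332--6343.

\bibitem{Kanel} Ya. I. Kanel', Stabilization of the solutions of the equations of combustion theory
with finite initial functions, Mat. Sb., 65 (1964), 398--413.

\bibitem{LRR} J. La, J.-M. Roquejoffre, and L. Ryzhik, A uniform bound for solutions to a
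thermo-diffusive system, arXiv:2304.08922.

\bibitem{LW} Y. Li and Y. Wu, Stability of traveling front solutions with algebraic spatial decay
for some autocatalytic chemical reaction systems, SIAM J. Math. Anal., 44 (2012), 1474--1521.

\bibitem{LV} P.-L. Lions and C. Villani, R\'egularit\'e optimale de racines carr\'ees, C. R. Acad.
Sci. Paris S\'er. I, 321 (1995), 1537--1541.

\bibitem{Marion} M. Marion, Qualitative properties of a nonlinear system for laminar flames without
ignition temperature, Nonlinear Anal., 9 (1985), 1269--1292.

\bibitem{MP} R. H. Martin and M. Pierre, Nonlinear reaction-diffusion systems, in: Nonlinear
Equations in the Applied Sciences, Academic Press, 1992, 363--398.

\bibitem{MS} B. J. Matkowsky and G. I. Sivashinsky, An asymptotic derivation of two models in flame
theory associated with the constant density approximation, SIAM J. Appl. Math., 37 (1979),
686--699.

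\bibitem{Muratov} C. B. Muratov, A global variational structure and propagation of disturbances in
reaction-diffusion systems of gradient type, Discrete Contin. Dyn. Syst. B, 4 (2004), 867--892.

\bibitem{OR} R. Oliver-Bonafoux and E. Risler, Global convergence towards pushed travelling fronts
for parabolic gradient systems, arXiv:2306.04413.

\bibitem{RW} B. de Rijk and J. van Winden, Stability and dynamics of planar fronts in
reaction-diffusion systems under nonlocalized perturbations, arXiv:2601.05832.

\bibitem{Roq} J.-M. Roquejoffre, Eventual monotonicity and convergence to travelling fronts for the
solutions of parabolic equations in cylinders, Ann. Inst. H. Poincar\'e C, 14 (1997), 499--552.

\bibitem{Rothe} F. Rothe, Convergence to pushed fronts, Rocky Mountain J. Math., 11 (1981),
617--634.

\bibitem{Siv} G. I. Sivashinsky, Diffusional-thermal theory of cellular flames, Combust. Sci.
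Technol., 15 (1977), 137--146.

\bibitem{Wang} W. Wang, Uniform bounds for a thermo-diffusive system beyond exponential growth,
arXiv:2609.06741.

\bibitem{WXZ} C.-H. Wu, D. Xiao, and M. Zhou, Complete classification of traveling waves and
resolution of linear conjecture in monostable systems, arXiv:2409.12463.

\end{thebibliography}
\end{document}
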